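\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\Pd}{\mathbb P}\newcommand{\Gd}{\mathbb G}
\newcommand{\Ad}{\mathbf A}\newcommand{\Ed}{\mathbb E}
\newcommand{\Dm}{\mathscr D}\newcommand{\Ym}{\mathscr Y}\newcommand{\Lm}{\mathscr L}
\newcommand{\Bm}{\mathscr B}\newcommand{\Hm}{\mathscr H}\newcommand{\Pm}{\mathscr P}
\newcommand{\mf}{\mathfrak m}\newcommand{\zf}{\mathfrak z}
\newcommand{\rf}{\mathfrak r}\newcommand{\vf}{\mathfrak v}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\Lie}{Lie}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
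\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Manin--Peyre conjecture for pencils]
{The Manin--Peyre conjecture\\ for pencils of almost homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The thin set version of the Manin--Peyre conjecture is proved, with
equidistribution, for a class of smooth projective varieties on which a
solvable group acts with orbits of codimension one. The dimension, the Picard
number and the number of degenerate fibres are unrestricted. The class includes
pencils of flag varieties and of spherical varieties of semisimple rank one and
type $T$.
\end{abstract}

\subjclass[2020]{Primary 14G05; Secondary 11D45, 14M27, 37A44}
\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Manin's conjecture}
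Let $X$ be a smooth projective rational variety over $\Q$ with big
anticanonical class, and let $H$ be the height attached to an adelic metric on
$\omega_X^{-1}$. The conjecture of Manin and Peyre \cite{FMT,Pe95}, in its thin
set version \cite{Pe03,LST}, asks for a thin set $Z\subset X(\Q)$ with
\begin{equation}\label{MP}
 \#\{x\in X(\Q)\setminus Z: H(x)\le B\}
 =(1+o(1))\,\alpha(X)\beta(X)\tau_H(X)\,B(\log B)^{\rk\Pic X-1}.
\end{equation}

Most results that hold for whole classes of varieties, outside the range of the
circle method, require a group with a dense orbit. Examples are flag varieties
\cite{FMT}, toric varieties \cite{BT}, compactifications of vector groups
\cite{CLT} and wonderful compactifications \cite{GMO}. Blomer, Br\"udern,
Derenthal and Gagliardi \cite{BBDG} treat spherical varieties of semisimple
rank one and type $T$, subject to conditions that they verify by linear
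programming in each example. Very recently Takloo-Bighash, Tanimoto and
Tschinkel \cite{TTT} settled compactifications of semisimple groups, of a class
of spherical homogeneous spaces, and of solvable groups. For solvable groups
that are neither tori nor unipotent they assume a strict normal crossings
boundary.

The next case is that of \emph{complexity one}, where the general orbit of a
solvable group has codimension one. For tori, it is among the classes put
forward in \cite[\S1.1]{BBDG}. Such a variety is swept out by a pencil of
almost homogeneous varieties. It is not enough to add up asymptotic formulae
for the members of the pencil: the sum of their leading constants diverges, and
the main term comes from members whose height is a power of $B$. In this paper
we prove \eqref{MP} for pencils without base points, under conditions on the
singularities.

\subsection{Solvable pencils}
Let $G$ be a split connected solvable group over $\Q$. A \emph{solvable pencil}
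is a smooth projective $G$-variety $X$ with a $G$-invariant morphism
$f\colon X\to\Pd^1$ whose generic fibre $X_\eta$ is geometrically integral of
positive dimension and contains a dense orbit $O_\eta$ with connected
stabilizers. The complement $\partial=X_\eta\setminus O_\eta$ is a reduced
divisor. We impose a splitting condition and a condition on the fibres.
\begin{itemize}
\item[(S)] The closures in $X$ of the components of $\partial$ are
geometrically irreducible, and so are the components of the fibres $X_y$ with
$y\in\Pd^1(\Q)$.
\item[(F)] For $y\in\Pd^1(\Q)$ the pair $(X,X_y)$ is log canonical. The fibres
over the other closed points have canonical singularities.
\end{itemize}
Thus any number of fibres over rational points may be reducible, for instance
reduced with normal crossings. We also need one of the following two
conditions on the generic fibre.
\begin{itemize}
\item[(L)] The pair $(X_\eta,\partial)$ is log canonical.
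\item[(T)] The group $\mathsf G=\SL_2\times\Gd_{\rm m}^r$ acts on $X$ over
$\Pd^1$, and $G$ is the image of its Borel subgroup in $\operatorname{Aut}X$.
An open subset of $X$ is equivariantly isomorphic over $\Pd^1$ to
$Y\times\mathsf G/\mathsf H$, where $Y\subset\Pd^1$ is open and $\mathsf H$ is
a subgroup of the diagonal torus that projects onto the diagonal torus of
$\SL_2$.
\end{itemize}
Condition (L) holds for normal crossings boundaries and for flag varieties
\cite{KS}. Condition (T) says that the general fibre is a split spherical
variety of the type considered in \cite{BBDG}. None of the further conditions
of that paper is required.

\subsection{The main result}

\begin{theorem}\label{main}
Let $X$ be a solvable pencil that satisfies {\rm(S)}, {\rm(F)} and one of
{\rm(L)}, {\rm(T)}. Then $-K_X$ is big, and there is a thin set
$Z\subset X(\Q)$ such that \eqref{MP} holds for every adelic metric on
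$\omega_X^{-1}$. The points counted equidistribute in $X(\Ad)$ with respect to
Peyre's Tamagawa measure.
\end{theorem}

The set $Z$ consists of the closure of $\partial$, finitely many fibres, and
the fibres in which a component of $\partial$ becomes reducible over $\Q$. If
the components of $\partial$ are geometrically irreducible over $\Q(\Pd^1)$,
then $Z$ is not Zariski dense. Otherwise $Z$ may be dense, and necessarily so
(Section~\ref{examples}). In this second case, and only there, the proof uses
the zero-free half-plane for Dedekind zeta functions from the recent preprints
\cite{OA,Liu}, stated below as Theorem~\ref{qrh}.

\begin{cor}\label{blow}
Let $V$ be a smooth projective variety such that the constant pencil
$V\times\Pd^1$ satisfies the hypotheses of Theorem~\ref{main}. Let
$y_1,\dots,y_k\in\Pd^1(\Q)$ be distinct, and let $V_1,\dots,V_k\subsetneq V$ be
smooth, geometrically irreducible closed subvarieties, stable under $G$ in case
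{\rm(L)} and under $\mathsf G$ in case {\rm(T)}. Then the blow-up of
$V\times\Pd^1$ in $\bigcup V_i\times\{y_i\}$ satisfies the Manin--Peyre
conjecture on a dense open subset.
\end{cor}

One may take for $V$ a split flag variety, a smooth projective split toric
variety, or any of the varieties $X_1,\dots,X_8$ of \cite{BBDG}. There is no
bound on $k$.

Theorem~\ref{main} does not cover all varieties of complexity one. Pencils with
base points, multiple components of fibres, and disconnected stabilizers such
as type $N$ lie outside its scope.

\subsection{The methods}
We do not estimate the number of points on individual fibres. The adelic group
$G(\Ad)$ acts on $X(\Ad)\times\R$, where the second coordinate records the
logarithmic height, and the normalized counting measure on this space is
$G(\Q)$-invariant. Part~\ref{p1} sets this up.

In Part~\ref{p2} we average the counting measure over $G(\Ad)/G(\Q)$ and
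evaluate the result. The reducible fibres produce a correlation of divisor
functions along linear forms, to which we apply Matthiesen's theorem \cite{Ma}.
The horizontal boundary produces Dedekind zeta functions of varying fields. For
earlier uses of such correlations in fibrations see \cite{BMS,FLS}.

In Part~\ref{p3} we remove the average by proving that a $G(\Q)$-invariant
measure with the correct average is the Tamagawa measure. The use of first
contacts with the boundary at large primes, together with an induction along
the lower central series, is an idea of \cite{TTT}. We apply it to a limit
measure on the total space. No uniformity in the fibre is then needed, and this
is what allows the passage to families.

\medskip\noindent\emph{Notational remarks.}
The adeles of $\Q$ are $\Ad$. A point $y\in\Pd^1(\Q)$ is represented by a
primitive vector with maximum norm $\|y\|$. The $J$-fold divisor function is
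$d_J$. For measures, $\|\cdot\|$ and $O(\cdot)$ refer to total variation.
Implied constants may depend on $X$ and on the test functions, but not on
$y$, $p$ or $B$. The letters $C$ and $c$ denote large and small positive
constants of this kind.

\part{Heights and Tamagawa measures on solvable pencils}\label{p1}

\section{Geometry}\label{geo}

Write $G=U\rtimes T_1$ with $U$ unipotent and $T_1$ a split torus. The orbit
$O_\eta$ has a point over $\Q(\Pd^1)$ by \cite{Ro}. Its stabilizer maps onto a
subtorus of $T_1$; let $T$ be a complementary subtorus. The normal subgroup
$U\rtimes T$ is still transitive, and we replace $G$ by it. The stabilizers now
lie in $U$, and $O_\eta\cong T\times\mathbb A^a$. The projection $\pi$ to $T$ is
equivariant and its fibres are the $U$-orbits. Put $n=\dim T$, and
$e_\chi=\chi\circ\pi$ for characters $\chi$ of $T$. Let $\Dm_0$ be the set of
closures of the components of $\partial$.

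Choose a squarefree integral binary form $P$ with at least one rational root, a
finite set of places $S_0\ni\infty$, and a smooth projective model of $X$ and
of the action over the $S_0$-integers. We can arrange the following over the
scheme $Y=\{P\ne0\}$. The morphism $f$ is smooth. The complement $O$ of the
divisors in $\Dm_0$ is $Y\times T\times\mathbb A^a$, and the fibres of
$O\to Y\times T$ are $U$-orbits. The divisor $\sum_{D\in\Dm_0}D$ has reduced
fibres, and the geometric components of the fibres of $D$ are parameterized by
a finite \'etale cover $C_D\to Y$. There is a $G$-invariant volume form
$\omega$ on $O$; it exists because the stabilizers are unipotent. We enlarge
$S_0$ when convenient.

Let $L_1,\dots,L_k$ be the primitive rational linear factors of $P$, and let
$\Dm_i$ be the set of components of the fibre $F_i$ over $L_i=0$. Put
\[
 \Dm=\Dm_0\cup\dots\cup\Dm_k,\qquad J_i=\#\Dm_i,\qquad N=\sum_{i=1}^k(J_i-1).
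\]
By (F) all fibres are reduced. Those other than the $F_i$ are normal and
geometrically connected, hence geometrically integral. After multiplying by
units on $Y$ we may therefore assume that $e_\chi$ and $\omega$ have divisors
supported on $\Dm$. Write $\Div\omega=-\sum a_DD$, and define cocharacters
$t_D$ by $\langle\chi,t_D\rangle=\ord_De_\chi$. For $h\in\R^\Dm$ put
\[
 Ah=\sum_Dh_Dt_D\in\R^n,\qquad \kappa h=\sum_Da_Dh_D .
\]

\begin{lemma}\label{pic}
{\rm(a)} The group $\Pic X=\Pic X_{\overline\Q}$ is the quotient of $\Z^\Dm$ by
the divisors $\Div e_\chi$ and $F_i-F_1$. Its rank is $\rho=J_0-n+N+1$.

{\rm(b)} The effective cone is generated by $\Dm$, and $-K_X$ is a combination
of all $D\in\Dm$ with positive coefficients. In particular $-K_X$ is big.

{\rm(c)} The $t_D$ with $D\in\Dm_0$ generate the cocharacter lattice, and
$(A,\kappa)$ maps $\R^{\Dm_0}$ onto $\R^{n+1}$.
\end{lemma}

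\begin{proof}
Part (a) follows from (S), since $O_\eta$ has trivial Picard group and its
units are multiples of the $e_\chi$. Every nonempty complete linear system has
a $G$-stable member, and this gives the effective cone. Take $n+a$ elements of
$\Lie G$ that span the relative tangent space at the generic point. Their wedge
product is a section of $\omega_{X/\Pd^1}^{-1}$, because $f$ is smooth outside
codimension two. It vanishes on every $D\in\Dm_0$, because the vector fields
are tangent to $D$. Adding $\frac2k\sum F_i$ proves (b).

The geometric generic fibre is rational, so its Picard group is torsion free.
Hence the characters embed primitively in the lattice of its boundary divisors,
which is the first claim in (c). The second holds because $-K_{X_\eta}$ is not
numerically trivial.
\end{proof}

Thus $(\Pic X)_\R^\vee$ is the space of $h\in\R^\Dm$ with $Ah=0$ for which
$\sum_{D\in\Dm_i}h_D$ is independent of $i\ge1$. Peyre's constant $\alpha(X)$
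is the volume of the compact polytope
\[
 \Pm=\{h\in(\Pic X)^\vee_\R: h\ge0,\ \kappa h=1\}
\]
for the quotient by $\mathrm d\kappa$ of the measure normalized by
$(\Pic X)^\vee$. Since $X$ is split and rational, $\beta(X)=1$ and there is no
Brauer--Manin obstruction.

\section{Heights and local measures}

\subsection{Heights}
Choose Weil functions $\lambda_v=(\lambda_{D,v})_{D\in\Dm}$, given by the model
for $v\notin S_0$, such that
\begin{equation}\label{weil}
 \langle\chi,A\lambda_v(x)\rangle=-\log|e_\chi(x)|_v,\qquad
 \sum_{D\in\Dm_i}\lambda_{D,v}(x)=\log\frac{\|y\|_v}{|L_i(y)|_v}
 \qquad(y=f(x),\ i\ge1).
\end{equation}
This is possible because $F_1,\dots,F_k$ and the divisors of a basis of the
$e_\chi$ are linearly independent. Metrize $\omega_X$ by
$\log\|\omega\|_v=\kappa\lambda_v$, so that $\log H=\kappa\sum_v\lambda_v$. We
work with this metric until the end of the proof. The Tamagawa measure is
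\[
 \tau=\tau_\infty\prod_p(1-p^{-1})^\rho\tau_p,\qquad \tau_v=|\omega|_v/\|\omega\|_v .
\]

For $g\in G(\Ad)$, $x\in X(\Ad)$ and local generators $\vartheta$ of $\omega_X$
put
\[
 c(g,x)=\sum_v\log\frac{\|\vartheta(g_vx_v)\|_v}{\|(g_v^*\vartheta)(x_v)\|_v}.
\]
This is a continuous cocycle. Its term at $p\notin S_0$ vanishes for
$g_p\in G(\Z_p)$, and on $O$ its term at $v$ is
$\kappa\lambda_v(g_vx_v)-\kappa\lambda_v(x_v)$. We obtain an action
\[
 g(x,t)=(gx,t+c(g,x))\qquad\text{on}\qquad \Omega=X(\Ad)\times\R .
\]
Since $g^*\tau=e^{-c(g,\cdot)}\tau$, it preserves $\mu=\tau\otimes e^t\dd t$. In
case (T) the same formula defines an action of $\SL_2(\Ad)$.

Let $\Ym$ be the set of $y\in Y(\Q)$ over which the fibre of every $C_D$ is the
spectrum of a field $K_{D,y}$. Its complement is thin. Let $Z$ be the
complement in $X(\Q)$ of $\bigcup_{y\in\Ym}O_y(\Q)$, and put
\[
 \nu_B=\frac1{B(\log B)^{\rho-1}}\sum_{x\in X(\Q)\setminus Z}\delta_{(x,\,\log H(x)-\log B)} .
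\]
This measure on $\Omega$ is $G(\Q)$-invariant. It is locally finite by
Lemma~\ref{pic}(b). We will prove that $\nu_B\to\alpha(X)\mu$ vaguely.

\subsection{Measures on the fibres}
Let $\sigma_v$ be the measure $\max(1,|x|_v)^{-2}\dd x$ on $\Pd^1(\Q_v)$, and
disintegrate $\tau_v=\int\tau_{v,y}\dd\sigma_v(y)$. The measure $\tau_{v,y}$
depends continuously on $y\in Y(\Q_v)$. Fix continuous functions
$\varphi_v\colon X(\Q_v)\to[0,1]$ with $\varphi_v=1$ for $v\notin S_0$. Let
$\mf_{v,y}$ be the image of $\varphi_v\tau_{v,y}$ under $\lambda_v$, multiplied
by $(1-p^{-1})^{-n}$ if $v=p$. It is a measure on $\R^\Dm$. Put
\[
 \vf_{p,y}=\sum_{m}\delta_{m\log p},
\]
where $m\in\Z_{\ge0}^\Dm$ vanishes on $\Dm_0$ and satisfies
$\sum_{D\in\Dm_i}m_D=v_p(L_i(y))$ for $i\ge1$. Let $\epsilon_D$ denote the
standard basis vectors of $\R^\Dm$.

\begin{lemma}\label{local}
Let $y\in Y(\Q_v)$.

{\rm(a)} One has $\|\mf_{v,y}\|\ll\bigl(1+\log^+(\|y\|_v^{\deg P}/|P(y)|_v)\bigr)^C$.

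{\rm(b)} If $p\notin S_0$ and $p\nmid P(y)$, and $C_D$ has $r_D(p)$ points over
$\F_p$ above $y$, then
\[
 \mf_{p,y}=\delta_0+\sum_{D\in\Dm_0}\frac{r_D(p)}p\,\delta_{\epsilon_D\log p}+O(p^{-3/2}).
\]

{\rm(c)} If $p\notin S_0$, $p\mid P(y)$ and $p^2\nmid L_i(y)$ for all $i$, then
$\mf_{p,y}=\vf_{p,y}+O(p^{-1/2})$.
\end{lemma}

\begin{proof}
Each smooth $\F_p$-point of the fibre carries $\tau_{p,y}$-mass $p^{-n-a}$. In
(b), the set $O_y(\Z_p)$ has mass $(1-p^{-1})^n$. First contacts with $D$ have
mass $r_D(p)/p+O(p^{-3/2})$ by the Lang--Weil estimate, and the rest has mass
$O(p^{-2})$. In (c), the smooth points contribute $\vf_{p,y}+O(p^{-1/2})$ for
the same reason.

To treat the singular points, take a log resolution $X'\to X$ of
$f^*\{P=0\}$ that is an isomorphism away from the singular locus of this
divisor. Let $N_E$ be the multiplicity of a component $E$ of the total
transform and $A_E$ its log discrepancy over $X$. By (F) we have $A_E\ge N_E$.
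Over irrational roots of $P$, inversion of adjunction
\cite[Theorem~5.50]{KM} gives $A_E>N_E$ for exceptional $E$. Moreover $N_E\ge2$
for every exceptional $E$.

Let $p\notin S_0$ and $v_p(P(y))=b\ge1$. Consider a residue disc of $X'$ on
exactly the components $E_1,\dots,E_j$. There are $O(p^{\dim X-j})$ such discs.
In suitable coordinates, a local parameter at the root of $P$ near $y$ pulls
back to a constant unit times $\prod z_i^{N_i}$, and the measure is
$\prod|z_i|^{A_i-1}\dd z$. These discs therefore contribute
\[
 \ll\sum_{m_i\ge1,\ \sum m_iN_i=b}p^{-\sum m_i(A_i-N_i)}
\]
to $\|\mf_{p,y}\|$. This is always $\ll b^{\dim X}$. Over a singular point of
the fibre the sum is empty if $b=1$. At an irrational root at most one $E_i$ is
not exceptional, and over a singular point at least one is, so the sum is
$O(1/p)$. This proves (c), and (a) outside $S_0$. For $v\in S_0$ the same
computation in finitely many charts gives (a).
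\end{proof}

\part{The asymptotic formula on average}\label{p2}

\section{Divisor sums over the base}

Put $d(y)=\prod_{i=1}^kd_{J_i}(|L_i(y)|)=\prod_p\|\vf_{p,y}\|$. For a function
$w$ on $\Ym$ and $Q\ge2$ write
\[
 \Ed_Q\,w=Q^{-2}(\log Q)^{-N}\sum_{y\in\Ym,\ \|y\|\le Q}d(y)w(y).
\]

\subsection{An upper bound}
The following lemma is of the type of \cite{Er,NT}. We include a proof because
we need it in residue classes.

\begin{lemma}\label{erdos}
For each $p$ let $F_p(y)$ be a function of $y\bmod p$ and of $b=v_p(P(y))$,
nondecreasing in $b$, with $1\le F_p\le(1+b)^C$. Suppose that its mean over
$\Pd^1(\Z_p)$ is at most $1+N'/p+O(p^{-3/2})$. Then there are probability
measures $\varpi_p$ on $\Pd^1(\Z_p)$, of density $1+O(1/p)$ where $b=0$ and
$O((1+b)^C)$ elsewhere, with the following property. If
$\Bm\subset[-2Q,2Q]^2$ is a square of side at least $Q^{1/2}$, if
$q\le Q^{1/40}$, and if $w\ge0$ is a function on $\Pd^1(\Z/q)$, then
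\[
 \sum_{\substack{y\in\Bm\ \mathrm{primitive}\\ P(y)\ne0}}w(y)\prod_pF_p(y)
 \ll\vol(\Bm)\Bigl((\log Q)^{N'}\int w\prod_p\mathrm d\varpi_p+Q^{-c}\max w\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\varpi_p$ have density proportional to
$F_p^*=F_p+C'p^{-1/2}(1+b)^C\mathbf 1_{b\ge1}$ with $C'$ large. Fix a large
constant $\Lambda$. The $y$ for which $P(y)$ has a divisor
$p^j\in[Q^{c'},Q^{1/10}]$ with $j\ge2$ number $O(\vol(\Bm)Q^{-c'/2})$. As
$F=\prod F_p\ll Q^\eps$, we may discard them, for any fixed $c'>0$.

Order the prime powers in $P(y)$ by the size of the prime. Let $m$ be the
longest initial product not exceeding $Q^{1/10}$, let $p_*$ be the next prime,
and put $F_m=\prod_{p\mid m}F_p$. If $p_*$ does not exist or exceeds
$Q^{1/40}$, then $F\ll F_m$; in this case put $\sigma=0$ and $r=1$. Otherwise
$Q^{1/(r+1)}<p_*\le Q^{1/r}$ with $r\ge40$. Since $y$ was not discarded,
$m>Q^{1/20}$ and $p_*>e^{8\Lambda}$. With $\sigma=\Lambda r/\log Q\le1/8$ we
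have in both cases
\[
 F\ll C_1^re^{-\Lambda r/20}F_m\,m^\sigma ,
\]
where $C_1$ does not depend on $\Lambda$.

Writing each $F_pp^{\sigma b}$ as the sum of its increments in $b$ expresses
$F_mm^\sigma$ as a sum over $e\mid m$ of nonnegative functions of $y\bmod e$.
As $qe\le Q^{1/8}$, the sum of each term against $w$ over $\Bm$ is at most a
constant times $\vol(\Bm)$ times its mean. Extending the sum to all
$Q^{1/r}$-smooth $e$ gives the mean of
$w\prod_{p\le Q^{1/r}}F_pp^{\sigma b}$. For $p\nmid q$, the factor
$p^{\sigma b}$ changes the local mean by $O((p^\sigma-1)/p+p^{-3/2})$, and
these terms have sum $O_\Lambda(1)$. For $p^j\,\|\,q$, the mean of
$F_pp^{\sigma b}$ on a class modulo $p^j$ is at most $p^{\sigma j}$ times that
of $F_p^*$. Hence the mean is
$\ll_\Lambda q^\sigma(\log Q)^{N'}\int w\prod\mathrm d\varpi_p$. Since
$q^\sigma\le e^{\Lambda r/40}$, the sum over $r$ converges for large $\Lambda$.
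\end{proof}

\subsection{Dedekind zeta functions}
The next theorem was announced in \cite{OA} for Dirichlet $L$-functions and
over $\Q(\sqrt{-3})$. For arbitrary number fields see \cite{Liu}, and also
\cite{CW}.

\begin{theorem}\label{qrh}
There is an absolute constant $\theta<1$ such that no Dedekind zeta function
vanishes in $\Re s>\theta$.
\end{theorem}

Let $y\in\Ym$ with $\|y\|\le Q$. The field $K=K_{D,y}$ has bounded degree and
discriminant $O(Q^C)$. Let $r_D(p)$ be its number of primes of norm $p$, and
$\gamma_{D,y}$ the residue of $\zeta_K$. By the explicit formula, and by
Littlewood's bound for $\zeta_K$ in a zero-free half-plane,
\begin{equation}\label{zeta}
 \sum_{p>x}\frac{r_D(p)-1}p\ll x^{-c}(\log Q)^2,\qquad
 \#\{\mathfrak a:\mathrm N\mathfrak a\le x\}=\gamma_{D,y}x+O(x^{1-c}Q^\eps).
\end{equation}
This is our only use of Theorem~\ref{qrh}, and \eqref{zeta} is trivial if
$K=\Q$. Put
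\[
 M_D(y)=\sup_{x\ge1}\,\exp\sum_{p\le x}\frac{r_D(p)-1}p,\qquad M=\prod_{D\in\Dm_0}M_D .
\]
By \cite[Theorem~01]{HT},
\begin{equation}\label{HR}
 \#\{\mathfrak a:\mathrm N\mathfrak a\le x\}\ll M_D(y)\,x\qquad(x\ge1).
\end{equation}
Let $R=\prod_vR_v$, where $R_p(y)=1+Cp^{-1/2}$ if $p\notin S_0$ and
$p\,\|\,P(y)$, and $R_v(y)$ is the right hand side of Lemma~\ref{local}(a)
otherwise. Finally let $\eps_z(y)$ be the minimum of $1$ and
\[
 \sum_{p>z,\ p\mid P(y)}p^{-1/2}+\#\{(p,i):p>z,\ p^2\mid L_i(y)\}
 +\sum_{D\in\Dm_0}\Bigl|\sum_{p>z}\frac{r_D(p)-1}p\Bigr| .
\]

\begin{lemma}\label{ui}
One has $\Ed_Q(MR)^2\ll1$ and
$\lim_{z\to\infty}\limsup_{Q\to\infty}\Ed_Q\,\eps_z=0$.
\end{lemma}

\begin{proof}
Put $z_1=(\log Q)^{1/2}$ and $z_2=(\log Q)^\Lambda$ with $\Lambda$ large. For
$D\in\Dm_0$ let $X_p(y)=(r_D(p)-1)/p$ if $p\notin S_0$ and $p\nmid P(y)$, and
$X_p(y)=0$ otherwise. This is a function of $y\bmod p$. The curve $C_D$ is
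geometrically irreducible by (S), so Weil's bound shows that $X_p$ has mean
$O(p^{-3/2})$, both for the uniform measure and for $\varpi_p$.

Primes dividing $P(y)$ contribute $O(R)$ to $M$. Primes above $z_1$ contribute
$O(1)$, trivially up to $z_2$ and by \eqref{zeta} beyond. Under
$\prod\varpi_p$ the $X_p$ are independent, so by Doob's inequality
$\sup_{x\le z_1}\exp\sum_{p\le x}X_p$ has bounded moments of every order. Apply
Lemma~\ref{erdos} with $q=\prod_{p\le z_1}p$, with $N'=N$ and with
$F_p=\|\vf_{p,y}\|R_p^4$, enlarged to a power of $1+b$ for $p\in S_0$. The
factor $R_\infty^4$ is integrable, and it is absorbed by summing over squares
of side $Q^{1/2}$. This proves the first claim.

Consider the first two terms of $\eps_z$. Lemma~\ref{erdos} with $q=p^2$ shows
that a prime $p\le z_2$ contributes $O(p^{-3/2})$ to their expectation. Primes
above $z_2$ contribute $O(z_2^{-1/2}\log Q)$ to the first term. They affect the
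second for only $O(Q^2/z_2)$ points $y$. Since $\sum_{\|y\|\le Q}d(y)^2\ll
Q^2(\log Q)^C$, these points are negligible by Cauchy's inequality.

In the last term we may replace the summands with $p\le z_2$ by $X_p$, at the
cost of a multiple of the first term. The range $z<p\le z_1$ contributes
$O(z^{-1/2})$ by Lemma~\ref{erdos}, and the range $p>z_2$ contributes $o(1)$ by
\eqref{zeta}. For fixed $j$, the unweighted mean of
$(\sum_{z_1<p\le z_2}X_p)^{2j}$ is $O_j(z_1^{-j})$, since all moduli involved
are powers of $\log Q$. For large $j$, Cauchy's inequality shows that the
points where this sum exceeds $z_1^{-1/4}$ are negligible.
\end{proof}

\subsection{Equidistribution of factorizations}
Call a tuple $\mathbf h=(h_1,\dots,h_k)$ of multiplicative functions
\emph{admissible} if $0\le h_i\le d_{J_i}$ and $\inf_ph_i(p)>0$. Let
$\Pi_{\mathbf h}$ be the product probability measure on $\widehat\Z^2$ whose
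density at $p$ is proportional to $\prod_ih_i(p^{v_p(L_i(y))})$. Put
\[
 \mathfrak S(\mathbf h)=\prod_p\frac{\int_{\Z_p^2}\prod_ih_i(p^{v_p(L_i(y))})\dd y}
 {\prod_i\int_{\Z_p}h_i(p^{v_p(x)})\dd x},\qquad
 \overline{\mathbf h}(Q)=\prod_i\frac1Q\sum_{x\le Q}h_i(x).
\]
The Euler factors are $1+O(p^{-2})$. Fix a compact convex body
$\mathscr K\subset\R^2$ on which no $L_i$ vanishes, and put
\[
 \Pi_{\mathbf h,Q}=\frac1{Q^2\vol(\mathscr K)\,\mathfrak S(\mathbf h)\,\overline{\mathbf h}(Q)}
 \sum_{y\in Q\mathscr K\cap\Z^2}\prod_ih_i(|L_i(y)|)\,\delta_y .
\]
We use the following special case of the main theorem of \cite{Ma}, with the
main term evaluated as it is there for pretentious functions. It rests on the
inverse theorem of Green, Tao and Ziegler \cite{GTZ}.

\begin{theorem}[Matthiesen]\label{mat}
For every fixed admissible $\mathbf h$, one has
$\Pi_{\mathbf h,Q}\to\Pi_{\mathbf h}$ weakly as $Q\to\infty$.
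\end{theorem}

From now on write $\Lm=\log B$. Let $\vf_y$ be the convolution of the
$\vf_{p,y}$. It is the counting measure on the vectors $(\log x_D)$ attached to
the factorizations $|L_i(y)|=\prod_{D\in\Dm_i}x_D$. Let $\Xi$ be the cone of
vectors $\xi\ge0$, indexed by $\Dm\setminus\Dm_0$, for which
$\sum_{D\in\Dm_i}\xi_D$ is independent of $i$. Let $\mathrm d\xi$ be its
lattice-normalized measure.

\begin{prop}\label{equi}
On $\Pd^1(\Ad)\times\R^{\Dm\setminus\Dm_0}$, the measures
\[
 \Lm^{-N-1}\sum_{y\in\Ym}\|y\|^{-2}\int\delta_{(y,\,h/\Lm)}\dd\vf_y(h)
\]
converge vaguely to
$\bigl(\sigma_\infty\prod_p(1-p^{-1})^{N+1}\|\vf_{p,y}\|\,\sigma_p\bigr)\otimes\mathrm d\xi$.
\end{prop}

\begin{proof}
Let $\mathbf d=(d_{J_i})$, and fix real numbers $\alpha_D\ge0$. Suppose that an
admissible tuple $\mathbf h$ agrees with $\mathbf d$ at the primes above $z$.
Let $\mathbf h^Q$ be obtained from it by using, at the primes $z<p\le Q^2$, the
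Euler factors of
\[
 x\longmapsto\sum_{\prod_{D\in\Dm_i}x_D=x}\ \prod_{D\in\Dm_i}x_D^{-\alpha_D/\log Q}.
\]
For $\mathbf d^Q$ take $z=1$. Summing over the largest $x_D$ first, one finds
that $\overline{\mathbf d^Q}(Q)/(\log Q)^N$ tends to the integral of
$\exp(-\sum\alpha_D\xi_D)$ over the product of the unit simplices. We claim
that
\begin{equation}\label{shift}
 \Pi_{\mathbf d^Q,Q}\to\Pi_{\mathbf d}.
\end{equation}
This needs an argument, because $\mathbf d^Q$ varies with $Q$.

We have $\Pi_{\mathbf d^Q,Q}\ll\Pi_{\mathbf d,Q}$. If \eqref{shift} fails, then
along some sequence the left hand side tends to $(1+\phi)\Pi_{\mathbf d}$ with
$\phi$ bounded, and $|\int_{\mathscr A}\phi\dd\Pi_{\mathbf d}|>\delta>0$ for
some residue class $\mathscr A$. Let $\mathbf h$ be as above. Changing finitely
many Euler factors multiplies the summand by a bounded function of finitely
many valuations, and multiplies the normalization by the mean of that function.
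Hence $\Pi_{\mathbf h^Q,Q}\to(1+\phi)\Pi_{\mathbf h}$ along the same sequence.
Moreover the density of $\Pi_{\mathbf h^Q}$ with respect to $\Pi_{\mathbf h}$
is bounded, since $\sum_{p\le Q^2}(\log p)/p\ll\log Q$. It is a product of
independent factors of mean one, each tending to $1$, so it tends weakly to
$1$.

Starting from $\mathbf h_0=\mathbf d$, we can therefore choose $Q_j$
successively so that $\mathbf h_j=\mathbf h_{j-1}^{Q_j}$, formed with
$z=Q_{j-1}^2$, satisfies
\[
 \Bigl|\int_{\mathscr A}\phi\dd\Pi_{\mathbf h_j}\Bigr|>\delta,\qquad
 |\Pi_{\mathbf h_j,Q_j}(\mathscr A)-\Pi_{\mathbf h_j}(\mathscr A)|>\delta .
\]
The pointwise limit of the $\mathbf h_j$ is admissible and agrees with
$\mathbf h_j$ at the primes up to $Q_j^2$. It contradicts Theorem~\ref{mat}.
This proves \eqref{shift}.

By uniqueness of Laplace transforms, $(\log x_D/\log Q)$ is asymptotically
uniform on the product of simplices, independently of the class of $y$ in
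$\widehat\Z^2$ and of $y/Q$. Vectors $y$ divisible by a prime above $z$ have
relative weight $O(z^{-1})$, so we may restrict to primitive vectors.
Lemma~\ref{erdos} bounds the contribution of the neighbourhoods of the lines
$L_i=0$. The complement of $\Ym$ has $O(Q^{2-c})$ points of height at most $Q$
\cite[Chapter~13]{Se}, so it is negligible. The proposition follows on summing
over $Q$. Indeed, Haar measure on primitive vectors in $\Z_p^2$ projects to
$(1-p^{-1})\sigma_p$, and
$\|y\|^{-2}\dd y=\sigma_\infty\otimes\mathrm d\log\|y\|$ on $\R^2/\pm1$.
\end{proof}

\section{The averaged counting measure}

For a $G(\Q)$-invariant Radon measure $\nu$ on $\Omega$ and
$0\le w\in C_c^\infty(T(\R)^+)$ put
\[
 \overline\nu=\int_{U(\Ad)/U(\Q)}u_*\nu\dd u,\qquad
 \nu^w=\int_{T(\widehat\Z)}\int_{T(\R)^+}w(s)\,(s's)_*\overline\nu\dd s\dd s' .
\]
Compact groups and quotients carry probability measures, and $\mathrm ds$ is
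Lebesgue measure in logarithmic coordinates.

\begin{prop}\label{average}
One has $\nu_B^w\to\alpha(X)\bigl(\int w\bigr)\mu$ vaguely as $B\to\infty$.
\end{prop}

It suffices to test against $\varphi(x)w_1(t)$, where $\varphi=\prod\varphi_v$
and $0\le w_1\in C_c^\infty(\R)$.

\subsection{Step 1: Unfolding}
The rational points of each fibre of $O\to Y\times T$ form one $U(\Q)$-orbit,
and unipotent groups have Tamagawa number one. Also
$T(\Ad)=T(\Q)\times T(\widehat\Z)\times T(\R)^+$. Hence the averaged sum over
$O_y(\Q)$ unfolds to an integral over $O_y(\Ad)$ against the invariant measure
\[
 H(x)\,\|y\|^{-2}\ \tau_{\infty,y}\prod_p(1-p^{-1})^{-n}\tau_{p,y}.
\]
Let $\mf_y$ be the convolution of all $\mf_{v,y}$, and let
$W(s,t)=w(e^{-s})e^tw_1(t)$ on $\R^{n+1}$. By \eqref{weil}, we have to evaluate
\[
 I_\Psi=\Lm^{1-\rho}\sum_{y\in\Ym}\|y\|^{-2}\int W(Ah,\kappa h-\Lm)\,\Psi(h/\Lm)\dd\mf_y(h)
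\]
for $\Psi=1$. On the support of $\mf_y$ all $h_D$ are bounded below, and
$\sum_{D\in\Dm_i}h_D=\log\|y\|$ for $i\ge1$. By Lemma~\ref{pic}(b), only $h$
with $h/\Lm$ at distance $o(1)$ from $\Pm$ contribute. We may therefore take
$\Psi$ smooth and compactly supported, with values in $[0,1]$. Then
$\|y\|\le B^C$.

\subsection{Step 2: The horizontal variables}
Let $\zf_y$ be the product over $D\in\Dm_0$ of the measures
$\sum\mathrm N\mathfrak a^{-1}\delta_{\log\mathrm N\mathfrak a}$, where
$\mathfrak a$ runs over the integral ideals of $K_{D,y}$. Its Euler factors
$\zf_{p,y}$ have inverses $\delta_0+O(1/p)$ for convolution. Put
$\rf_{p,y}=\mf_{p,y}*\zf_{p,y}^{-1}$ and $\rf_{\infty,y}=\mf_{\infty,y}$, and
let $\rf_y$ be their convolution. Then $\mf_y=\zf_y*\rf_y$, and
\[
 I_\Psi=\Lm^{-N-1}\sum_y\|y\|^{-2}\int V_y(h)\dd\rf_y(h),
\]
where
\[
 V_y(h)=\Lm^{n+1-J_0}\int W\bigl(A(h+\zeta),\kappa(h+\zeta)-\Lm\bigr)\,
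 \Psi\Bigl(\frac{h+\zeta}\Lm\Bigr)\dd\zf_y(\zeta).
\]
For $\xi\in\R^{\Dm\setminus\Dm_0}$ let $\Theta(\xi)$ be the integral of $\Psi$
over the affine subspace of $\xi+\R^{\Dm_0}$ where $(A,\kappa)=(0,1)$, with the
quotient measure. By Lemma~\ref{pic}(c) this is a continuous function of
compact support. Let $\xi$ be the projection of $h/\Lm$. By \eqref{HR}, a unit
cube has $\zf_y$-mass $O(M(y))$. Hence
\begin{equation}\label{Vup}
 V_y(h)\ll M(y)(\Theta(\xi)+o(1)),
\end{equation}
with an implied constant independent of $\Psi$. Now suppose that $\Psi$ is
supported in the open positive orthant, and that $h_D$ is bounded for
$D\in\Dm_0$. Then all ideals involved have norm at least $B^c$, and
\eqref{zeta} gives
\begin{equation}\label{Vas}
 V_y(h)=\Theta(\xi)\Bigl(\int W\Bigr)\prod_{D\in\Dm_0}\gamma_{D,y}+o(M(y)).
\end{equation}

\subsection{Step 3: Truncating the Euler product}
Let $z$ exceed the primes in $S_0$. Let $\rf_y^z$ be obtained from $\rf_y$ by
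replacing $\rf_{p,y}$ with $\vf_{p,y}$ for $p>z$. Lemma~\ref{local} gives
$\rf_{p,y}=\delta_0+O(p^{-3/2})$ for $p\nmid P(y)$, $p\notin S_0$, and then
\[
 \|\rf_y\|+\|\rf_y^z\|\ll d(y)R(y),\qquad
 \|\rf_y-\rf_y^z\|\ll d(y)R(y)(\eps_z(y)+z^{-1/2}).
\]
By \eqref{Vup}, Lemma~\ref{ui} and Cauchy's inequality, we may replace $\rf_y$
with $\rf_y^z$. The error tends to zero as $B\to\infty$ and then $z\to\infty$.
In the same way we may replace $\gamma_{D,y}$ with its partial Euler product
$\prod_{p\le z}(1-p^{-1})\prod_{\mathfrak p\mid p}(1-\mathrm N\mathfrak p^{-1})^{-1}$,
which is $O(M_D(y))$.

Fix $z$. By Lemma~\ref{ui} and Proposition~\ref{equi}, we may restrict $y$ to a
large compact subset of $Y(\Q_v)$ for $v=\infty$ and $v\le z$, with arbitrarily
small error. On such a set the measures $|\rf_{v,y}|$ and $\vf_{p,y}$ at these
places are uniformly tight. Up to another small error they displace $h$ by a
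bounded amount. Thus \eqref{Vas} applies, and only their total masses matter.

\subsection{Step 4: Computing the leading constant}
Multiplied by the Euler factors of the $\gamma_{D,y}$, the total mass of
$\rf_{p,y}$ is $(1-p^{-1})^{J_0-n}\tau_{p,y}(\varphi_p)$. Let $\Psi$ be
supported in the open orthant. We apply Proposition~\ref{equi}, and use
$J_0-n+N+1=\rho$ and $\int\tau_{v,y}\dd\sigma_v=\tau_v$. The primes $p>z$
contribute factors $1+O(p^{-2})$. Letting $z\to\infty$ we obtain
\[
 \lim_{B\to\infty}I_\Psi=\tau(\varphi)\int W\int_\Xi\Theta\dd\xi
 =\tau(\varphi)\int W\int_\Pm\Psi .
\]
The last equality holds because $A$ maps $\Z^{\Dm_0}$ onto $\Z^n$.

The part of $\Pm$ outside the open orthant has measure zero. If $\Psi$ is
supported in a small neighbourhood of it, then $\Theta$ is bounded and
$\int_\Xi\Theta$ is small. By \eqref{Vup} and Lemma~\ref{ui},
$\limsup I_\Psi\ll(\int_\Xi\Theta^2)^{1/2}$ is then small as well. Hence
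$I_1\to\alpha(X)\tau(\varphi)\int W$, which proves
Proposition~\ref{average}.\qed

\medskip
The averages are taken over compact subsets of $G(\Ad)$. So
Proposition~\ref{average} implies that $\nu_B$ is bounded on compact sets. Let
$\nu$ be any vague limit point. It is $G(\Q)$-invariant, and shrinking the
support of $w$ gives
\begin{equation}\label{mean}
 \int_{T(\widehat\Z)}s_*\overline\nu\dd s=\alpha\mu,\qquad\alpha=\alpha(X).
\end{equation}

\part{Removing the average}\label{p3}

\section{Invariant measures}

\subsection{Large primes}
Give $\Omega$ the probability measure proportional to
$\tau\otimes e^{-|t|}\dd t$, under which all coordinates are independent. Let
$\Phi$ be a bounded measurable function on $\Omega$ with values in a separable
Hilbert space. For a finite set of places $S\ni\infty$, let $\Phi_S$ be
obtained by integrating out the $x_p$ with $p\notin S$. If all $\Phi_S$ vanish,
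then so does $\Phi$.

\begin{lemma}\label{tail}
Let $I_j$ be disjoint finite sets of primes outside $S$, and let $c_j>0$ with
$\sum1/c_j=\infty$. Along a subsequence,
$c_j\|\Phi_{S\cup I_j}-\Phi_S\|_2^2\to0$.
\end{lemma}

\begin{proof}
The differences $\Phi_{S\cup I_j}-\Phi_S$ are the projections of $\Phi$ to
mutually orthogonal subspaces. Their squared norms therefore have a finite sum.
\end{proof}

Along this subsequence, $\Phi_{S\cup I_j}-\Phi_S\to0$ in mean square whenever
the coordinates in $I_j$ are drawn from a law of density $O(c_j)$. The
functions below are equivariant almost everywhere, and we take strictly
equivariant versions \cite[Appendix~B]{Zi}. Then $\Phi_S$ is equivariant for
group elements supported in $S$.

For $D\in\Dm_0$ let
\[
 E_p(D)=\{x\in X(\Z_p): f(x)\in Y(\Z_p),\ \lambda_p(x)=\epsilon_D\log p\}.
\]
This set has measure $(1+o(1))/p$, and its fibres over $Y(\Z_p)$ have measure
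$O(1/p)$. On it, $\pi(x)\in t_D(p)T(\Z_p)$ and $\|\omega\|_p=p^{a_D}$.

\subsection{The torus}

\begin{prop}\label{torus}
One has $\overline\nu=\alpha\mu$.
\end{prop}

\begin{proof}
Let $\eta$ be a nontrivial character of $T(\widehat\Z)$. By \eqref{mean},
$\int\eta(s)s_*\overline\nu\dd s=\Phi\mu$ with $|\Phi|\le\alpha$, and it
suffices to show that $\Phi=0$. Extend $\eta$ trivially on $U(\Ad)T(\Q)$. Then
$\Phi\circ g=\eta(g)\Phi$ for $g\in U(\Ad)T(\Q)T(\widehat\Z)$.

By Lemma~\ref{pic}(c), the Dirichlet character $\chi=\eta\circ t_D$ is
nontrivial for some $D\in\Dm_0$. Choose disjoint pairs of large primes $(p,q)$
with $q/p\to1$ and $\sum1/p=\infty$, such that $\chi(p/q)=\zeta\ne1$ is
constant. Draw $x_p\in E_p(D)$ and $x'_q\in E_q(D)$ uniformly. Then draw
$x_p'\in O(\Z_p)$ and $x_q\in O(\Z_q)$ uniformly in the same fibres of $f$. The
laws of $(x_p,x_q)$ and $(x'_p,x'_q)$ both have density $O(p)$.

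There is $g=(g_p,g_q,g_\infty)$ with $g_px_p=x_p'$, $g_qx_q=x_q'$ and
$g_\infty=t_D(q/p)$. Its image in $T(\Ad)$ lies in $t_D(q/p)T(\widehat\Z)$, and
$\eta(g)=\zeta$. Moreover $g_\infty\to1$, and the cocycle equals
$a_D\log(q/p)+c(g_\infty,x_\infty)$, which tends to zero uniformly.
Lemma~\ref{tail} now gives $\Phi_S=\zeta\Phi_S$ for every $S$.
\end{proof}

\subsection{The unipotent radical}
Let $e_p$ be the component at $p$ of the standard character of $\Ad/\Q$.

\begin{lemma}\label{moves}
Assume {\rm(L)}, and let $\ell\colon U\to\Gd_{\rm a}$ be a nonzero
homomorphism. For a set of primes of positive density there is a random pair
$(x,x')$ in $X(\Z_p)$, both of whose marginals have density $O(p)$, such that
$x'=ux$ for some $u\in U(\Q_p)$ with
\[
 c(u,x)=0,\qquad \Re\, e_p(\ell(u))\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
If $\ell$ is nonzero on the stabilizer of the generic point of $X$, take
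$x'=x$. Otherwise there is a regular function $\phi$ on $O_\eta$ with
$\phi(ux)=\phi(x)+\ell(u)$.

Let $\pi_1,\dots,\pi_n$ be the coordinates of $\pi$, and let
$\partial_i\in\Lie T$ be dual to the $\mathrm d\log\pi_i$. At the generic point
of $D\in\Dm_0$, the sheaf $T_{X/\Pd^1}(-\log D)$ is the direct sum of the span
of the $\partial_i$ and the common kernel $\mathscr V$ of the
$\mathrm d\log\pi_i$. We claim that for some $D$ there is a section of
$\mathscr V$ that sends $\phi$ to a function with a pole along $D$. If not,
\[
 \vartheta=\mathrm d\phi-\sum_i(\partial_i\phi)\,\mathrm d\log\pi_i
\]
has logarithmic poles along $\partial$ in codimension one. By (L) and
\cite[Theorem~1.5]{GKKP}, it extends to a logarithmic form on a log resolution
of the geometric generic fibre. On a smooth projective rational variety the
residue sequence shows that such forms are spanned by logarithmic derivatives
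of units on the complement of the boundary. So $\vartheta$ is a combination of
the $\mathrm d\log\pi_i$. This is impossible, since $\vartheta$ restricts to
$\mathrm d\ell$ on $\Lie U$. Fix $D$ as claimed.

Pass to an \'etale neighbourhood of the generic point of $D$ over a number
field, in which $D$ becomes a smooth geometrically integral divisor
$D'=\{s=0\}$. If $t_D=0$, take \'etale coordinates that include $s$, $f$ and
all $\pi_i$. If $t_D\ne0$, change the basis of characters and extract a root so
that $\pi_1$ is a positive power of $s$ and the other $\pi_i$ are units. Then
take coordinates $s,f,\pi_2,\dots,\pi_n,w_1,\dots,w_a$. In either case expand
$\phi=\sum s^{-i}\phi_i$ with $\phi_i$ regular on $D'$, shrinking $D'$ as
needed.

Let $p$ be large and split completely in the number field. The coordinates give
a map $D'(\Z_p)\times p\Z_p^\times\to E_p(D)$ that locally preserves measure and
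has fibres of bounded size. On its domain,
$\phi\equiv\sum_{i\ge1}s^{-i}\phi_i\bmod\Z_p$. We partition the domain into
pieces on which $f$ and $\pi$ are constant and $e_p(\phi)$ has mean
$O(p^{-1/2})$.

If $t_D=0$, then $\phi$ has a pole of some order $j\ge1$, and we may assume
that $\phi_j$ is a unit. Let only $s$ vary. The mean is $-1/(p-1)$ if $j=1$. It
is zero if $j\ge2$, by the substitution $s\mapsto s(1+p^{j-1}b)$ with
$b\in\Z_p$.

If $t_D\ne0$, then $\mathscr V$ is spanned by the $\partial/\partial w_i$. So
for some $w=w_i$ there is a largest $j\ge1$ with
$\partial\phi_j/\partial w\ne0$, and we may assume that this derivative is a
unit. The $\phi_i$ with $i>j$ are algebraic over the other coordinates of $D'$.
Hence there is a smooth fibration of $D'$ in geometrically integral curves on
which these $\phi_i$ and the other coordinates are constant. Fix $s$ and a
curve. If $j\ge2$ the mean vanishes, by the substitution
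$w\mapsto w+p^{j-1}b$. If $j=1$ it is $O(p^{-1/2})$ by Weil's bound.

Now draw two points independently from a random piece, and let $x,x'$ be their
images. They lie in $E_p(D)$ and in one $U(\Q_p)$-orbit. So $x'=ux$ with
$c(u,x)=0$ and $\ell(u)=\phi(x')-\phi(x)$. The expectation of $e_p(\ell(u))$ is
$O(1/p)$. Hence $\Re\,e_p(\ell(u))\le\frac12$ with probability at least
$\frac14$, and we condition on this event.
\end{proof}

\begin{prop}\label{unip}
If {\rm(L)} holds, then $\nu=\alpha\mu$.
\end{prop}

\begin{proof}
For continuous $\psi$ on $U(\Ad)/U(\Q)$, Proposition~\ref{torus} gives
$\int\psi(u)u_*\nu\dd u=\Phi_\psi\,\mu$ with
$|\Phi_\psi|\le\alpha\|\psi\|_\infty$. It suffices to show that
$\Phi_\psi=\alpha\int\psi$. Let $U=U_1\supset U_2\supset\cdots$ be the lower
central series. Suppose that this holds for $U_j(\Ad)$-invariant $\psi$, as it
does for $j=1$. By Fourier analysis on $U_j/U_{j+1}$, it remains to prove
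$\Phi_\psi=0$ when $\psi$ is $U_{j+1}(\Ad)$-invariant and transforms under
$U_j(\Ad)$ by the character attached to a nonzero rational linear form $\ell_0$
on $U_j/U_{j+1}$. Let $\Hm$ be the $L^2$-closure of these functions.

As $|\psi|^2$ is $U_j(\Ad)$-invariant, Cauchy's inequality gives
$|\Phi_\psi|^2\le\alpha\Phi_{|\psi|^2}=\alpha^2\|\psi\|_2^2$. Hence
$\Phi_\psi=\langle\psi,\Phi\rangle$ for a bounded $U(\Ad)$-equivariant map
$\Phi\colon\Omega\to\Hm$.

If $j=1$, put $\ell=\ell_0$. If $j\ge2$, choose $u_0\in U_{j-1}(\Q)$ such that
the homomorphism $\ell(u)=\ell_0([u_0,u])$ is nonzero. Let $p$ be large, and
let $\psi\in\Hm$ be fixed by $U(\Z_p)$. We claim that
\begin{equation}\label{coef}
 \Re\langle u\psi,\psi\rangle\le\tfrac12\|\psi\|_2^2\qquad
 \text{if $u\in U(\Q_p)$ and $\Re\,e_p(\ell(u))\le\tfrac12$}.
\end{equation}
For $j=1$ this is clear. For $j\ge2$, the vector $u\psi$ is an eigenvector of
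the $p$-component of $u_0$ with eigenvalue $e_p(\pm\ell(u))\ne1$. So it is
orthogonal to $\psi$. Vectors fixed by almost all $U(\Z_p)$ are dense in $\Hm$.
Hence \eqref{coef} holds for each $\psi\in\Hm$ up to an error $o(1)$ as
$p\to\infty$, uniformly in $u$.

Apply Lemma~\ref{tail} to the pairs of Lemma~\ref{moves}. The values of
$\Phi_{S\cup\{p\}}$ at $x'$ and at $x$ differ by the action of $u$. Hence
$u\Phi_S-\Phi_S\to0$ in mean square along a sequence of primes. By \eqref{coef}
and dominated convergence, $\Phi_S=0$ for every $S$.
\end{proof}

\section{Fibres of type $T$}

Under (T) the boundary need not be log canonical. We use the action of $\SL_2$
in place of Lemma~\ref{moves}.

The space $\mathsf G/\mathsf H$ is a torsor over the complement of the diagonal
in $\Pd^1\times\Pd^1$. Its structure group is the quotient $\mathsf Q$ of the
diagonal torus by $\mathsf H$. Let $\iota\colon\Gd_{\rm m}\to\mathsf Q$ be
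induced by the torus of $\SL_2$. The open $G$-orbit has coordinates
$(z_1,z_2,w)$ with $z_1\ne z_2$ and $w\in\mathsf Q$. A matrix $g\in\SL_2$ with
bottom row $(g_3,g_4)$ acts by
\begin{equation}\label{act}
 g(z_1,z_2,w)=(gz_1,\ gz_2,\ \iota(g_3z_1+g_4)\,w).
\end{equation}
The torus of $G$ acts simply transitively on the pairs $(z_1-z_2,w)$. Up to
units on $Y$, this pair is $\pi$.

\begin{prop}\label{typeT}
If {\rm(T)} holds, then $\nu=\alpha\mu$.
\end{prop}

\begin{proof}
We first show that $\nu$ is $\SL_2(\Q)$-invariant. For $\gamma\in\SL_2(\Q)$,
the set $O\setminus\gamma O$ lies in the divisors $\{z_i=r\}$ for some
$r\in\Q$. Consider a $U(\Ad)$-translate of an adelic point on the closure of
such a divisor. It reduces to a general point of $\{z_i=\infty\}$ at only
finitely many primes. These reductions are independent events of probability
$\gg1/p$, so the translates form a $\mu$-null set. By
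Proposition~\ref{torus}, this $U(\Ad)$-invariant set is $\nu$-null. Hence the
points of $O\setminus\gamma^{\pm1}O$ contribute nothing to the limit, and
$\gamma_*\nu=\nu$.

Cover $\SL_2(\Ad)/\SL_2(\Q)$ by a Siegel set $\mathsf K\mathsf A\mathscr F$.
Here $\mathsf K$ is compact, $\mathscr F$ is a bounded fundamental domain for
$U(\Q)$, and conjugation by $\mathsf A$ keeps bounded subsets of $U(\Ad)$
bounded. Let $\phi\in C_c(\Omega)$ and $F(g)=(g_*\nu)(\phi)$. There is
$\phi'\in C_c(\Omega)$ with $|\phi|\circ(gsu)\le\phi'\circ(su')$ for all
$g\in\mathsf K$, $s\in\mathsf A$ and $u,u'\in\mathscr F$. Averaging over $u'$
and using Proposition~\ref{torus} shows that $F$ is bounded. The constant term
of $F$ is $\alpha\mu(\phi)$, so $F-\alpha\mu(\phi)$ is cuspidal. It remains to
show that $F$ is orthogonal to every cusp form $\psi$. By \cite{LL} we may
assume that $\psi$ is the restriction of a vector in an irreducible unitary
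cuspidal representation of $\mathrm{GL}_2(\Ad)$.

Integration over the Siegel set gives $\int\psi(g)g_*\nu\dd g=\Phi_\psi\mu$
with $\Phi_\psi\ll\|\psi\|_\infty$. The unit $z_1-z_2$ vanishes along some
$D\in\Dm_0$, say to order $m\ge1$. This $D$ is not one of the divisors
$z_i=\infty$. So it is $\mathsf G$-stable, and $z_1$ is regular at its generic
point. For large $p$, each nonempty fibre of $E_p=E_p(D)$ over $Y(\Z_p)$ is
therefore the single $G(\Z_p)$-orbit
\[
 z_1\in\Z_p,\qquad \pi\in t_D(p)T(\Z_p).
\]

For $x\in E_p$ let $\Gamma_x$ be the lattice spanned by $(z_1,1)$ and
$(z_2,1)$. The quotient $\Z_p^2/\Gamma_x$ is cyclic of order $p^m$. Let
$K_\Gamma\subset\SL_2(\Q_p)$ be the stabilizer of $\Gamma=\Gamma_x$. For all
$g\in K_\Gamma$ outside a proportion $O(1/p)$, both $g_3z_i+g_4$ are units. By
\eqref{act} we then have $gx\in E_p$ and $\Gamma_{gx}=\Gamma$. Also
$c(g,x)=0$, because $\omega$ is $\SL_2$-invariant. Hence the mean of
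$\Phi_\psi$ over $\{x\in E_p:\Gamma_x=\Gamma\}$ differs by $O(1/p)$ from that
of $\Phi_{\psi'}$, where $\psi'$ is the average of $\psi$ over $K_\Gamma$.

Now $\psi'$ is a $\mathrm{GL}_2(\Q_p)$-translate of $\psi$, multiplied by the
value of the spherical function at $\operatorname{diag}(p^m,1)$. By \cite{GJ},
$\|\psi'\|_\infty\ll p^{-1/4}$. So the mean of $\Phi_\psi$ over $x_p\in E_p$
tends to zero. Lemma~\ref{tail} gives $(\Phi_\psi)_S=0$ for every $S$, as
required.
\end{proof}

\section{Applications}\label{examples}

\subsection{Proof of Theorem~\ref{main}}
By Propositions~\ref{unip} and \ref{typeT}, $\nu_B\to\alpha(X)\mu$ vaguely. In
particular there are $O(B(\log B)^{\rho-1})$ points outside $Z$ with
$B/e<H\le B$, and there are finitely many of bounded height. Hence no mass
escapes to $t=-\infty$. Any other adelic metric has height $He^{\phi}$ with
$\phi$ continuous on $X(\Ad)$, and Tamagawa measure $e^{-\phi}\tau$. Restrict
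$\nu_B$ to the set $t+\phi(x)\le0$, whose boundary is $\mu$-null, and project
to $X(\Ad)$. The limit is $\alpha(X)e^{-\phi}\tau$. This gives both \eqref{MP}
and equidistribution.\qed

\subsection{Proof of Corollary~\ref{blow}}
The blow-up is equivariant and does not change the generic fibre. Its fibre
over $y_i$ is a reduced normal crossings divisor with two geometrically
irreducible components, and the other fibres are smooth. All covers $C_D$ have
degree one. So Theorem~\ref{main} applies with $\Ym=Y(\Q)$.\qed

\subsection{A dense exceptional set}
Let $G=\Gd_{\rm m}\times\Gd_{\rm a}^2$ act on $V=\Pd^1\times\Pd^2$ by scaling
and translation. It fixes pointwise the line $l=\{0\}\times l_\infty$. Let
$C\subset l\times\Pd^1$ be a smooth geometrically irreducible curve of degree
at least two over the second factor, and let $X$ be the blow-up of
$V\times\Pd^1$ in $C$. The generic fibre is the blow-up of $V$ in finitely many
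points of $l$, and its boundary has strict normal crossings. At a ramification
point of index $e$ the fibre has the local equation $x_1x_2+x_3^e=0$, which is
canonical. So Theorem~\ref{main} applies, with $\rho=4$.

If $y\in Y(\Q)$ is the image of a point of $C(\Q)$, then $X_y$ has Picard
number at least four. By \cite[Theorems~1 and~2]{TTT}, every dense open subset
of $X_y$ contains $\gg B(\log B)^3$ points of height at most $B$. These are in
addition to the points counted in \eqref{MP}. If $C(\Q)$ is infinite, then
\eqref{MP} therefore fails for every proper Zariski closed exceptional set.

\end{document}
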